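# The scaling limit of random walk on the range of random walk in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the graph distance and the effective resistance on the range of simple random walk on $\mathbb Z^3$ have scaling limits. The limits are metrics on the Brownian trace that are determined by the Brownian motion and induce the Euclidean topology. As a consequence, random walk on the range converges to a diffusion on the Brownian trace. The key step is to show that the three-dimensional Brownian trace is finitely ramified.

## 1. Introduction

Let $S$ be simple random walk on $\mathbb Z^d$. Let $G_{i,k}$ be the graph of vertices and edges it traverses between times $i$ and $k$, and put $G=G_{0,\infty}$.

### Previous results

The scaling limit of random walk on $G$ was found by Croydon [C1] for $d\ge5$ and by Croydon and Shiraishi [CS] for $d=4$. Shiraishi and Watanabe [SW] later obtained the exact four-dimensional normalization. In these dimensions the limiting space is a half-line. For $d=3$, loops survive at every scale, and [CS] offers no conjecture for the limit.

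The growth of distance and resistance for $d=3$ was studied by Burdzy and Lawler [BL]. Cut times and loop erasure place the expected end-to-end values between $cn^{1-\zeta}$ and $n^{5/6+o(1)}$, where $\zeta<1/2$ is the intersection exponent.

The strongest recent results concern the *Brownian block graph* $\mathcal B_N$. Its vertices are $N$ equal subintervals of $[0,1]$, adjacent when their Brownian images meet. Shiraishi [Sh] and Bäumler and Hutchcroft [BH] proved that $\mathcal B_N$ has a distance exponent. In addition, [BH] gives a resistance exponent and [Sh] constructs subsequential limiting pseudometrics. Both papers leave the random walk case open. Even the existence of its distance exponent is listed as open in [HLPS].

### New results

From now on $d=3$. Write $D_1$ for graph distance and $D_2$ for effective resistance, and set
$$b_p(n)=\mathbb E\,D_p(S_0,S_n;G_{0,n}),\qquad W^n_t=\sqrt{3/n}\,S_{\lfloor nt\rfloor}.$$
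Let $W$ be standard Brownian motion, $\mathcal K_1=W[0,1]$ and $\mathcal K_\infty=W[0,\infty)$.

**Theorem 1.** For $p\in\{1,2\}$ and $T\in\{1,\infty\}$ there is a metric $\mathsf D_{p,T}$ on $\mathcal K_T$ such that
$$\Big(W^n,\ \frac{D_p(S_{\lfloor ns\rfloor},S_{\lfloor nt\rfloor};G_{0,nT})}{b_p(n)}\Big)\Longrightarrow\big(W,\ \mathsf D_{p,T}(W_s,W_t)\big),$$
locally uniformly in the time variables and jointly in $p,T$. Moreover:

1. $\mathsf D_{p,T}$ is a measurable function of $W$ and a.s. induces the Euclidean topology.
2. $b_p$ is regularly varying, with index $\theta_p$ satisfying $1-\zeta\le\theta_2\le\theta_1\le5/6$.
3. The metrics are invariant under orthogonal maps. Replacing $W$ by $\lambda^{1/2}W_{\cdot/\lambda}$ multiplies $\mathsf D_{p,\infty}$ by $\lambda^{\theta_p}$.

**Theorem 2.** Almost surely, $\mathsf D_{2,\infty}$ is the resistance metric of a regular resistance form. Together with the occupation measure of $W$, this form defines a recurrent diffusion $\mathbb X$ on $\mathcal K_\infty$, started at $0$. Let $X$ be simple random walk on $G$ from $0$, and let $v=\lim_n 2n^{-1}\,\mathbb E\,\#\{\text{edges of }G_{0,n}\}$. Under the annealed laws,
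$$\big(\sqrt{3/n}\;X_{\lfloor t\,v\,n\,b_2(n)\rfloor}\big)_{t\ge0}\Longrightarrow(\mathbb X_t)_{t\ge0}.$$
In particular, $\mathbb X$ is self-similar with index $1/(2+2\theta_2)$.

**Theorem 3 (finite ramification).** There is a deterministic $m_*<\infty$ such that a.s. every point of $\mathcal K_\infty$ has arbitrarily small neighbourhoods in $\mathcal K_\infty$ whose boundaries have at most $m_*$ points.

**Corollary 4.** The end-to-end $D_p$-distance in $\mathcal B_N$ is $N^{\theta_p+o(1)}$ in probability. Hence $\theta_1$ is the distance exponent of [Sh, BH]. Almost surely, every connected subset of $\mathcal K_\infty$ with more than one point has Hausdorff dimension at least $2\theta_1$.

The last assertion gives the uniform lower bound left open in [Sh]. We do not determine the exponents or the slowly varying factors in $b_p$.

### Method

Brownian cut points give lower bounds on distances from typical points. They do not exclude exceptional connected sets along which travel is much faster, and excluding these is the main difficulty.

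We embed the walk in a level set of the metric graph Gaussian free field and show that sparse independent holes disconnect it (Section 5). A resampling argument then replaces the holes by bottlenecks of the path itself, of any prescribed type (Section 6). Every optimal flow spends a fixed fraction of its energy in such bottlenecks, and this forces uniqueness of the limit (Section 8).

Several ingredients have precedents.

- The tail bound and the use of record scales in Section 3 parallel [Sh]; see also [BH].
- Section 5 uses Lupu's coupling [Lu] and an exploration identity as in [DW]. Trading the free field against independent noise appears in [DGRSY].
- Section 6 is in the spirit of Aizenman and Grimmett [AG].
- Proving a bi-Lipschitz bound and then improving its constant is the strategy of Gwynne and Miller [GM]; compare [DG], and [MY] for resistance forms.

Constants $c,C$ are deterministic and may change from line to line. Probability spaces are complete.

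## 2. Brownian preliminaries

A time is *simple* for a path, or a family of paths, if the point occupied at that time is occupied at no other time. A *cut time* is an interior simple time whose past and future images are disjoint. A *link* is a nondegenerate compact interval of interior times, with simple endpoints, whose image is visited at no time outside the interval.

We use the following standard facts [MP]. Points and segments are polar. Every nontrivial Brownian subpath has positive capacity and zero $\mathcal H^2$-measure. The double points have dimension one. By Kaufman's theorem, $W$ a.s. doubles the dimension of every set of times.

We also use three results of Lawler [L1, L2, L3], in which $\zeta<1/2$.

- Two independent Brownian motions are disjoint until they leave $B(0,R)$ with a probability whose supremum over starting points on the unit sphere is $\asymp R^{-2\zeta}$.
- The set $\{t:W[0,t)\cap W(t,1]=\emptyset\}$ has dimension $1-\zeta$.
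- The expected number of edges separating $S_0$ from $S_n$ in $G_{0,n}$ is at least $cn^{1-\zeta}$, and a.s. infinitely many edges separate $0$ from infinity in $G$.

**Threading.** A closed set $F$ with $\mathcal H^2(F)=0$ does not disconnect a domain $O\subset\mathbb R^3$. So any $x,y\in O\setminus F$ are joined by a polygonal line in $O\setminus F$, through a prescribed third point if desired. With positive probability, a Brownian bridge from $x$ to $y$ stays in a given tubular neighbourhood of this line and hits a given nonpolar compact subset of that neighbourhood. The same holds when $O$ is a ball, $y\in\partial O\setminus F$, and the motion is conditioned to exit at $y$.

Finitely many such connections, with distinct prescribed points and their own forbidden sets, can be made disjoint. Choose the lines one at a time, adding the earlier lines and the other prescribed points to $F$. A similar construction appears in [CLSX].

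**Lemma 2.1.** A.s. the cut times of $W[0,\infty)$ accumulate at $0$ and $\infty$, and those of $W[0,1]$ accumulate at $0$ and $1$.

*Proof.* Nonsimple times have dimension $1/2<1-\zeta$, so $W[0,1]$ has a cut time $t$. From $W_1$, the path escapes to infinity avoiding $W[0,t]$ with positive probability. By scaling, the probability that $W[0,\infty)$ has a cut time in $(0,\varepsilon)$ is therefore positive and independent of $\varepsilon$. Since $W$ is transient and never returns to $0$, accumulation at $0$ is a germ event, and Blumenthal's law applies. Scaling and time reversal give the other assertions. ∎

**Lemma 2.2.** Fix $k,T,\varepsilon$. Any $k$ independent walks, rescaled as $W^n$, can be coupled with independent Brownian motions from the same points so that the following holds with probability $1-o(1)$, uniformly in the starting points. Corresponding paths are within $\varepsilon$ on $[0,T+1]$. Whenever $W^a_s=W^b_t$ with $s,t\le T$ (allowing $a=b$), the corresponding walks meet at times within $\varepsilon$ of $s$ and $t$.

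*Proof.* This is the usual hittability argument; compare [L2]. Use a strong approximation with error at most $n^{1/3}$ in lattice units.

Let $i\le Tn$ and let $R\in[n^{0.35},n^{0.45}]$ be a power of $4$. Consider the walk from its first exit of $B(S_i,R)$ after time $i$ until it has moved a further distance $R/4$. The normalized occupation measure of $l$ steps has expected Green energy $O(l^{-1/2})$. Hence this portion has capacity at least $c(\eta)R$ with conditional probability at least $1-\eta$.

For small $\eta$, a union bound shows that with probability $1-o(1)$, for every $i$, half of these portions have such capacity and all finish by time $i+\varepsilon n$. An independent walk started within $3n^{1/3}$ of $S_i$ has a uniformly positive chance of hitting at each of these scales. So it hits one of the portions within $\varepsilon n$ steps with probability $1-o(1)$.

Divide $[0,T]$ into intervals of length $\varepsilon$. Take two intervals that belong to different walks or are at least $2\varepsilon$ apart. Apply the strong Markov property when the walk in the second (later) interval first comes within $3n^{1/3}$ of the trace of the first. For nearby times of one walk the assertion is trivial. Finally, rename $\varepsilon$. ∎

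## 3. Subsequential limits

Fix $p\in\{1,2\}$ and let $q$ be its conjugate exponent. Put
$$\Delta_{i,k}=\max_{i\le i'\le k'\le k}D_p(S_{i'},S_{k'};G_{i',k'}),\qquad a_n=\mathbb E\Delta_{0,n}.$$
By the triangle inequality and Rayleigh monotonicity, $\Delta$ is subadditive and $\Delta_{i,k}$ bounds the diameter of $G_{i,k}$. Restart the walk each time $\Delta$ reaches $2a_n$. Each restart takes at most $n$ steps with probability at most $1/2$, and overshoots by at most one. Thus
$$\mathbb P(\Delta_{0,n}\ge3ka_n)\le2^{-k}.\tag{1}$$

For a finite union $U$ of closed intervals $[s,t]$, let $G^n_U$ be the union of the graphs $G_{\lfloor ns\rfloor,\lfloor nt\rfloor}$. Identify time $t$ with the vertex $S_{\lfloor nt\rfloor}$. For a finitely supported signed measure $\mu$ on $U$, define
$$E^n_U(\mu)=a_n^{-1}\min\Big\{\sum_e|\vartheta(e)|^p:\ \vartheta\text{ a flow on }G^n_U\text{ with divergence }\mu\Big\}.$$
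By duality,
$$E^n_U(\mu)^{1/p}=\sup\Big\{\int f\,d\mu:\ a_n^{1/p}\|df\|_q\le1\Big\}.\tag{2}$$
For $\mu=\delta_s-\delta_t$, the energy is the $D_p$-distance divided by $a_n$. Set
$$Z^n(s,t)=E^n_{[s,t]}(\delta_s-\delta_t),\quad d^n_T(s,t)=E^n_{[0,T]}(\delta_s-\delta_t),\quad \Delta^n(s,t)=a_n^{-1}\Delta_{\lfloor ns\rfloor,\lfloor nt\rfloor}.$$

Call a sequence of integers $n\to\infty$ *regular* if $a_k\le C(k/n)^{1/2}a_n$ for all $k\le n$ along it. Along such a sequence, (1) gives
$$\limsup_n\mathbb E\sup_{s\le T}\Delta^n(s,s+\delta)\le C_T\,\delta^{1/2}\log(1/\delta)\qquad(T<\infty,\ \delta\le1/2).$$
Thus $\Delta^n,d^n_1,d^n_\infty$ are tight, with continuous limits. By Skorokhod representation, a subsequence can be coupled so that a.s.:

- $W^n,\Delta^n,d^n_1,d^n_\infty$ converge locally uniformly to $W,\Delta,d_1,d_\infty$, and $Z^n$ converges at rational pairs;
- the last exit time of $W^n$ from each ball is bounded in $n$;
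- if $W_s=W_t$ and $I,I'$ are neighbourhoods of $s,t$, then $W^n(I)\cap W^n(I')\ne\emptyset$ for large $n$.

For the last property, include the intersection indicators of rational intervals in the representation and use Lemma 2.2. We call such a coupling a *realized limit*.

The function $Z^n$ drops when a large loop closes, so it is not equicontinuous. However,
$$Z^n(s,t)\le Z^n(s',t')+\Delta^n(s,s')+\Delta^n(t',t)\qquad(s\le s'\le t'\le t).\tag{3}$$
Hence the limiting values at rational pairs converge as $s'\downarrow s$ and $t'\uparrow t$. This defines $Z(s,t)$ for all $s<t$, and $\Delta(s,t)$ is the supremum of $Z$ over subintervals. We also write $Z(I)$ when $I=[s,t]$.

### Making cut points exact

Fix a realization and a finite set $\mathcal T\ni0$ of simple times. A *$\mathcal T$-set* is a finite union of closed intervals, possibly degenerate or unbounded, whose endpoints lie in $\mathcal T$. A measure on $U\cap\mathcal T$ is *balanced* if its image gives mass zero to each component of $W(U)$.

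**Lemma 3.1.** There are $\delta_n\to0$ with the following properties. For each $t\in\mathcal T$, contract the vertices visited during $[t-\delta_n,t+\delta_n]$ to a single vertex $\hat t$, deleting loops and keeping parallel edges. Use hats for the resulting graphs and energies. For all $\mathcal T$-sets $U,V$:

(a) For large $n$, $\hat G^n_U$ meets $\hat G^n_V$ if and only if $W(U)$ meets $W(V)$. If $W(U)\cap W(V)\subset W(\mathcal T)$, the graphs share no edges and share only the vertices $\hat t$ with $t\in U\cap V$.

(b) Uniformly over bounded sets of balanced $\mu$, the energy $E^n_U(\mu)$ is eventually bounded and $E^n_U(\mu)-\hat E^n_U(\mu)\to0$.

(c) If $s<t$ are simple and $(s_n,t_n)\to(s,t)$, then $Z^n(s_n,t_n)\to Z(s,t)$. Also, $Z$ is continuous at $(s,t)$.

*Proof.* Fix a small $\delta'>0$. By simplicity there is $\delta<\delta'$ such that, for $t\in\mathcal T$, the set $W[t-\delta,t+\delta]$ is visited only during $(t-\delta',t+\delta')$. The same holds for $W^n$ when $n$ is large. Contract using $\delta$.

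An intersection of $W(U)$ and $W(V)$ at distinct times occurs at interior times, so the walk reproduces it. If $W(U)\cap W(V)\subset W(\mathcal T)$, the two images are at positive distance once the $\delta$-neighbourhood of $\mathcal T$ is removed. Any common vertex is then a contracted one. This gives (a).

Boundedness in (b) follows because the components of $G^n_U$ correspond to those of $W(U)$ and have bounded normalized diameter. Let $f$ be admissible in (2). On the part of $G^n_U$ contracted to $\hat t$, its oscillation is at most
$$\eta=\max_{t\in\mathcal T}\Delta^n\big((t-\delta')_+,t+\delta'\big)^{1/p}.$$
Compose $f$ with a function of slope $0$ on these $|\mathcal T|$ intervals of values and slope $1$ elsewhere. The result is admissible on $\hat G^n_U$ and is within $|\mathcal T|\eta$ of $f$. Conversely, contraction can only decrease energy. Letting $\delta'\to0$ slowly proves (b).

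For (c), all intervals with endpoints within $\delta$ of $s,t$ have the same contracted graph, and the estimate just given applies to each of them. ∎

The lemma also applies to the path restricted to a bounded interval. In particular, limiting distances add in series at cut times.

A *decorated Brownian motion* is a Brownian motion $W$ together with a vector-valued field $(Z(s,t))_{s<t}$ satisfying two conditions. First, $Z(s',t')\to Z(s,t)$ as $s'\downarrow s$ and $t'\uparrow t$. Second, at each finite stopping time of $W$, the shifted pair is a copy of $(W,Z)$ independent of the past of the pair.

Every realized limit is a decorated Brownian motion. For deterministic times this follows from (c), since fixed times are simple. For a stopping time $\sigma$, approximate from above by discrete stopping times. Then use continuity at $(\sigma+s,\sigma+t)$, these times being a.s. simple for $0<s<t$.

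Write $\alpha(t)=\mathbb E\Delta(0,t)=\lim a_{\lfloor nt\rfloor}/a_n$, so that $\alpha(1)=1$.

**Proposition 3.2.** The full sequence of integers is regular. Consequently, for every realized limit and $s\le t$,
$$c\,(t/s)^{1/2}\le\alpha(t)/\alpha(s)\le\lceil t/s\rceil.\tag{4}$$

*Proof.* We first show that every realized limit satisfies
$$\alpha(M)\ge M^{1-\zeta-o(1)}\qquad(M\to\infty).\tag{5}$$
Let $F^\pm$ be the closed $\eta$-neighbourhoods of the segments $[0,\pm2e_1]$. Start independent Brownian motions $Y^-$ at $-2e_1$ and $Y^+$ anywhere in $B(2e_1,\eta)$, and stop them at radius $R$.

By Lawler's estimate and a similarity, they are disjoint with probability at least $cR^{-2\zeta}$. From any starting points in $B(0,3)$, that probability is at most $CR^{-2\zeta}$. By the strong Markov property, the probability that they are disjoint and $Y^\mp$ hits $F^\pm$ is at most $CR^{-2\zeta}\,\mathbb P(Y^\mp\text{ hits }F^\pm)$. Segments are polar. So we can fix $\eta$ such that, with probability at least $cR^{-2\zeta}$, the paths are disjoint, $Y^-$ avoids $F^+$, and $Y^+$ avoids $F^-$.

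Since $\Delta\not\equiv0$, subadditivity gives $\tau$ such that, with positive probability, $Z(0,\tau)>0$ and $\operatorname{diam}W[0,\tau]<\eta/2$. By Lemma 2.1, such a path has cut times $s<t$ with $Z(s,t)>0$. Place it in $B(0,\eta)$ and thread a bridge of duration one to each end. This shows that, with positive probability, a decorated path of duration $\tau+2$ from $-2e_1$:

- ends in $B(2e_1,\eta)$;
- has cut times $s<t$ with $Z(s,t)\ge c$;
- stays in $F^-$ until time $t$, and in $F^+$ from time $s$.

Take $R=M^{1/2}\log M$, and use $Y^\mp$ as the past and future of this path. Each subinterval of $[0,M]$ of length $\tau+2$ then contains, with probability at least $cR^{-2\zeta}$, two cut times of $W[0,M]$ with $Z\ge c$ between them. The series law gives (5).

Call $n$ a *record* if it maximizes $a_k/\sqrt k$ over $k\le n$. There are infinitely many records because $a_n\ge cn^{1-\zeta}$, and they form a regular sequence. If the ratios of consecutive records were unbounded, some realized limit would satisfy $\alpha(M)\le\sqrt M$ for all $M\ge1$, contradicting (5). So the ratios are bounded, and monotonicity of $a_n$ gives regularity. The upper bound in (4) is subadditivity. ∎

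**Lemma 3.3.** There are $\beta>0$ and a measurable rule, compatible with translation and Brownian scaling, that assigns to almost every finite Brownian path an interval between two of its cut times, called its *core*, with the following property. For every realized limit and every $\tau>0$,
$$\mathbb P\big(\operatorname{diam}W[0,\tau]\le\sqrt\tau/\beta,\ \ Z(\text{core})\ge\beta\alpha(\tau)\big)\ge2\beta.$$

*Proof.* Split $[0,N\tau]$ into $N$ equal intervals. Then $\Delta(0,N\tau)$ is at most the sum of their $Z$-values plus twice the largest of their $\Delta$-values. By (1) and (4),
$$c\sqrt N\,\alpha(\tau)\le N\,\mathbb EZ(0,\tau)+C\alpha(\tau)\log N.$$
A large fixed $N$ gives $\mathbb EZ(0,\tau)\ge c\alpha(\tau)$. By Lemma 2.1, we can select the core to contain $[\delta\tau,(1-\delta)\tau]$. For small fixed $\delta$, (3) and (4) give $\mathbb EZ(\text{core})\ge c\alpha(\tau)/2$. Apply (1) and the Paley–Zygmund inequality, and then take $\beta$ small. ∎

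## 4. Most scales are typical

Put
$$L=128,\qquad\rho_j=L^{-j},\qquad A=\{1\le|y|\le8\},\qquad A^+=\{1/2<|y|<16\}.$$
To define the *pieces at $(x,j)$* of a family of paths, apply $y\mapsto(y-x)/\rho_j$ and the corresponding time change. Then list in order the successive subpaths that run from a hit of $A$ to the next exit from $A^+$.

Pieces carry their decorations, whose values we do not rescale. Let $\nu_j$ be the law of the rescaled decorated motion, started from normalized surface measure on $\partial A$ and stopped on leaving $A^+$.

**Lemma 4.1.** Given $k,\delta,M$, there are $k_0$ and $\varepsilon_0>0$ such that the following holds for all large $J$. Take at most $k$ independent copies of any decorated Brownian motion, with arbitrary starting points. Fix $x$ and $J$ consecutive scales $j$. Let $F_j$ be sets of lists with $\nu_j^{\otimes i}(F_j)\le\varepsilon_0$ for $0\le i\le k_0$. Then, with probability at least $1-L^{-MJ}$, the list at $(x,j)$ lies in $F_j$ for at most $\delta J$ scales.

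The paths may be stopped on leaving a domain that contains all the shells.

*Proof.* Consider the spheres about $x$ with dyadic radii, down to half the smallest $\rho_j$. Call the path between successive visits to different spheres a *step*. Each step goes outward with conditional probability at least $2/3$. So for large $K$, except with probability $\frac12L^{-MJ}$, at most $KJ$ steps start on the $O(J)$ spheres in our range.

Ignore the at most $k$ scales whose shell $A^+$ contains a starting point. Each remaining piece contains a step, so there are at most $KJ$ pieces. At most $\delta J/3$ scales have more than $k_0=\lceil3K/\delta\rceil$ pieces.

Record the scales of the successive pieces of each path. Consecutive entries are equal or neighbouring among the retained scales, so there are at most $C^J$ such itineraries. Each piece is approached from outside its shell $A^+$. Its starting point therefore has bounded conditional density on $\partial A$. By the strong Markov property, the joint law of the pieces on a given itinerary is at most $C^J$ times the corresponding product of the $\nu_j$.

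Thus the probability that $F_j$ occurs at $\delta J/3$ or more of the scales having at most $k_0$ pieces is at most $C^J\varepsilon_0^{\delta J/3}$. Here $C$ does not depend on $\varepsilon_0$, which we now take small. ∎

For a realized limit, write $\alpha_j=\alpha(\rho_j^2)$.

**Lemma 4.2.** Given $\delta,M$, there is $C_0$ such that the following holds for every realized limit, every $x$, and all large $J$. With probability at least $1-L^{-MJ}$, all but $\delta J$ of any given $J$ consecutive scales satisfy
$$\Delta(s,t)\le C_0\alpha_j\quad\text{whenever }W[s,t]\subset B(x,16\rho_j).\tag{6}$$

*Proof.* Use the steps of the preceding proof. Treat the initial segment as a step from the next sphere outward. Give a step from radius $\varrho$ the cost $\Delta(\text{step})/\alpha(\varrho^2)$.

The duration of this step divided by $\varrho^2$ has a uniform conditional exponential tail. By (1) and subadditivity, so does its cost. Hence, with the required probability, the total cost of the steps in our range is at most $CJ$.

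An interval in (6) is covered by steps with $\varrho\le16\rho_j$. By (4), $\sum_{j:\,16\rho_j\ge\varrho}\alpha(\varrho^2)/\alpha_j\le C$. Thus the optimal constants in (6) sum over $j$ to at most $CJ$, and the claim follows. ∎

## 5. Sparse holes destroy all crossings

Take $k$ independent pieces of law $\nu_0$; decorations play no role in this section. Let $\mathbb L_r=r\mathbb Z^3\cap\{2\le|z|\le5\}$. Independently for each $z\in\mathbb L_r$, declare $\bar B(z,3r)$ a *hole* with probability $r^{1/3}$.

An *open crossing* is a connected set meeting both spheres of $\partial A$ that is a finite union of subpaths of the pieces, each of diameter at least $r$ and disjoint from the holes.

**Proposition 5.1.** The probability that there is an open crossing tends to zero as $r\to0$.

We use the Gaussian free field $\varphi$ on the metric graph of $N^{-1}\mathbb Z^3\cap B(0,40)$. Conductances are one, the boundary is wired to a vertex $o$, and $\varphi(o)=h:=N^{-1/2}$. We need two facts, due to Lupu [Lu]; see [ALS, Section 2] for this form.

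- **Strong Markov property.** Let $g$ be deterministic and continuous with $g(o)\le h$. Given the component of $o$ in $\{\varphi\ge g\}$ and the field on it, the conditional mean of $\varphi$ is the harmonic extension of those values.
- **Isomorphism.** The component of $o$ in $\{\varphi\ge0\}$ can be coupled to contain the traces of a Poisson process of random walk excursions from $o$, with intensity $h^2/2$ times the excursion measure.

*Proof of Proposition 5.1.*

**Step 1: holes disconnect the level set.** Let $N$ be large and even. Let $Y$ be an independent Brownian motion on the metric graph, started at $y_0=(7/2,0,0)$ and stopped on leaving $\{3<|y|<4\}$. Write "$o\leftrightarrow Y$ in $F$" if the component of $o$ in $F$ meets $Y$. We claim that
$$\mathbb P\big(o\leftrightarrow Y\text{ in }\{\varphi\ge0\}\setminus\text{holes}\big)\le2r^{1/8}\tag{7}$$
for small $r$ and all sufficiently large $N$.

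For $z\in\mathbb L_r$, choose $\chi_z\ge0$, linear on edges, equal to one on $B(z,r)$ and zero outside $B(z,3r)$, with Dirichlet energy at most $CrN$. Put $g_z=r^{-1/8}h\chi_z$ and $g=\sum_zg_z$. The Dirichlet norm $\sigma_z$ of $g_z$ is at most $Cr^{3/8}$, and $g\ge r^{-1/8}h$ on $\{3\le|y|\le4\}$.

On the component of $o$ in $\{\varphi\ge g\}$ we have $\varphi\ge g\ge0$. The strong Markov property therefore gives
$$h=\mathbb E\varphi(y_0)\ge r^{-1/8}h\;\mathbb P\big(o\leftrightarrow Y\text{ in }\{\varphi\ge g\}\big).\tag{8}$$

We pass from the event in (7) to the event in (8) one site at a time. At $z$, we abolish the possible hole and subtract $g_z$ from the field. Write $\varphi=\varphi'+\xi g_z/\sigma_z$, with $\xi$ standard normal and independent of $\varphi'$. Condition on $\varphi'$, $Y$ and the other holes.

Whether there is a connection avoiding $\bar B(z,3r)$ does not depend on $\xi$. If there is one, the conditional probability is one both before and after the change.

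Otherwise, let $\Xi$ be the set of values of $\xi$ that give a connection with neither the hole nor the shift at $z$. The conditional probability before the change is $(1-r^{1/3})\mathbb P(\xi\in\Xi)$. Afterwards it is
$$\mathbb E\big[e^{-\sigma_z\xi-\sigma_z^2/2};\,\xi\in\Xi\big]\ge(1-r^{1/3})\,\mathbb P(\xi\in\Xi)-\mathbb P\big(\sigma_z\xi+\sigma_z^2/2>r^{1/3}\big).$$
The error is at most $\exp(-cr^{-1/12})$. Summing over the $O(r^{-3})$ sites and using (8) proves (7).

**Step 2: passage to Brownian motion.** Now let $Y$ be Brownian motion in $\mathbb R^3$, started and stopped as before. Let $Y'$ be a Brownian motion started uniformly on the sphere of radius $8$ and stopped on leaving $\{6<|y|<9\}$. The pieces, the holes, $Y$ and $Y'$ are independent. Let $\mathcal C$ be the event that some open crossing is hit by both $Y$ and $Y'$ strictly before they stop. We claim that
$$\mathbb P(\mathcal C)\le C_k\,r^{1/8}.\tag{9}$$

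The number of Poisson excursions reaching $B(0,20)$ has mean $h^2/2$ times the effective conductance from that ball to $o$. This mean is of order one, so there are at least $k+1$ such excursions with probability at least $c_k$. After reaching the ball, they continue as independent walks. Couple these walks, and the walk embedded in the metric graph motion of Step 1, with Brownian motions by Lemma 2.2.

A Brownian motion from near radius $20$ hits each sphere of $\partial A$, before reaching radius $30$, with density bounded below. So we can extract subpaths of the $k+1$ motions whose joint law dominates $c_k$ times the law of the pieces and $Y'$. The last motion reaches the start of $Y'$ without entering $B(0,8)$, and hence without meeting a hole.

Suppose these subpaths realize $\mathcal C$. The crossing is at positive distance from the holes, and Lemma 2.2 reproduces its intersections, including those with $Y$ and $Y'$. Thus the event in (7) occurs, apart from an event whose probability tends to zero as $N\to\infty$ with $r$ fixed. This proves (9).

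**Step 3: open crossings are easy to hit.** Put $\tau=r^{2.01}$ and divide each piece into blocks of duration $\tau$. With probability $1-o(1)$:

- each piece lasts at most $1/r$;
- every subpath of duration at most $2\tau$ has diameter less than $r/2$;
- the normalized occupation measure of every full block has Newtonian energy at most $r^{-1.01}$.

The last property follows from scaling and a union bound, because $\iint_{[0,1]^2}|W_s-W_t|^{-1}ds\,dt$ has all moments. Indeed, by Jensen's inequality it suffices to consider $\int_0^1|W_t|^{-1}dt$, which by the Bessel equation is $|W_1|$ minus a standard normal variable.

On this event, an open crossing contains a full block within distance $r/2$ of each of its points. Choose one such block at each radius $3.2+2ir\le3.8$. The average of their occupation measures has energy at most
$$Cr\cdot r^{-1.01}+C\log(1/r)\le Cr^{-0.01}.$$
Hence $Y$ hits the crossing with conditional probability at least $cr^{0.01}$. The same holds independently for $Y'$, using radii in $[7,8]$. By (9), the probability of an open crossing is at most $o(1)+C_kr^{1/8-0.02}$. ∎

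## 6. Links of a prescribed type block all crossings

Fix a decorated Brownian motion and a Borel set $H$ of decoration values. An *$H$-link* is a link $I$ with $Z(I)\in H$.

A list of pieces is *$(H,m)$-blocked* if it has at most $m$ disjoint $H$-links, with images in the interior of $A$, that separate the two spheres of $\partial A$. This means that after the interiors of these time intervals are deleted, no component of the remaining image meets both spheres.

Call a scale $l$ *$H$-rich* if
$$\mathbb P\big(\operatorname{diam}W[0,\rho_l^2]\le\rho_l/\beta,\ \ Z(\text{core})\in H\big)\ge\beta.$$

**Proposition 6.1.** Given $k_1$ and $\varepsilon>0$, there are $m<\infty$ and a finite nonempty set $\Lambda\subset\mathbb N$, independent of the decoration and of $H$, with the following property. If at least half of $\Lambda$ is $H$-rich, then for each $k\le k_1$, a list of law $\nu_0^{\otimes k}$ is $(H,m)$-blocked with probability at least $1-\varepsilon$.

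*Proof.* Take $k_0,\varepsilon_0$ from Lemma 4.1 for $k_1$ paths, $\delta=1/200$ and $M=110$.

**Step 1: switches.** We build a local configuration that makes every possible connection, but makes none once its links are deleted.

Work at unit scale, with paths that start and end outside $B(0,16)$. A *dive* runs from a hit of $\bar B(0,2)$ to the next exit from $B(0,4)$. The complementary closed subpaths are the *outer paths*. An *arc* is the closure of a maximal subpath of an outer path that stays in $B(0,6)$ and meets $\bar B(0,4)$.

The *local data* consist of the arcs and the endpoints $(x_i,y_i)$ of the dives. Given the outer paths, the dives are independent decorated Brownian motions from $x_i$, conditioned to exit at $y_i$. Let $\ell$ be the number of arcs plus the number of dives. The dives form a *switch* if:

- **(S1)** the union of the arcs and dives is connected;
- **(S2)** the dives contain $\ell$ disjoint $H$-links whose deletion leaves pairwise disjoint parts of dives, each meeting at most one arc.

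The local data can be read from the list of pieces, a piece that starts on the inner sphere being in the middle of a dive. We will define *nice* data, and constants $l_0,\ell_0,c_0$, all independent of the decoration and of $H$, such that:

- for $i\le k_0$, the data are nice with $\nu_0^{\otimes i}$-probability at least $1-\varepsilon_0$;
- if $l_0$ is $H$-rich and the data are nice, a switch with at most $\ell_0$ links has conditional probability at least $c_0>0$.

Data with no dives count as nice, and as a switch with no links. Lists whose entrances and exits do not pair up in order cannot arise from the paths, and also count as nice.

Under $\nu_0^{\otimes i}$, a.s. the points $x_1,y_1,x_2,\dots$ are distinct and each lies on exactly one arc. This follows because points are polar, traces have zero area, and hitting distributions on spheres have densities. Also, each arc enters $B(0,4)$. Since rational times are simple, it has a point there that lies on no other arc.

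Choose $\ell_0$ so that $\ell\le\ell_0$ with probability at least $1-\varepsilon_0/2$. Choose $l_0$ so that $B(0,1)$ contains $\ell_0$ disjoint balls of radius $2\rho_{l_0}/\beta$.

Divide each dive alternately into *connectors* and *blocks*, beginning and ending with a connector. Blocks have duration $\rho_{l_0}^2$, and connectors other than the last have duration one. Give the first dive one more block than there are arcs, and give every other dive one block. There are $\ell$ blocks in all. Let $Q$ be the event that the dives last long enough for this division and that:

- each block lies in its own small ball;
- the connectors are pairwise disjoint;
- a connector meets blocks only in their adjoining end portions, outside the cores;
- each connector meets exactly one arc, and the intermediate connectors of the first dive between them meet every arc.

On $Q$, the cores are links. If their decorations all lie in $H$, the dives form a switch.

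Restricted to $Q$, the law of the block increments has a density $g$ with respect to the product of Wiener measures. By threading, $g>0$ almost everywhere on the set where all block diameters are at most $\rho_{l_0}/\beta$. Threading applies because core endpoints are cut times of their blocks, so the ends of a connector lie outside the closed set it must avoid.

Conditioning on an exit point only reweights the path. By the Markov property, $g$ is therefore also the density of the decorated blocks with respect to the product of their unconditioned laws.

Choose $g_0>0$, measurably in the local data, so that $\{0<g<g_0\}$ has measure at most $\beta^\ell/2$. If $l_0$ is $H$-rich, a switch then has probability at least $g_0\beta^\ell/2$. Call the data nice if $\ell\le\ell_0$ and $g_0\beta^\ell/2\ge c_0$. A sufficiently small $c_0$ gives both required properties.

**Step 2: surrounding the holes.** For large $J$, set
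$$r=\rho_{36J},\qquad\Lambda=\{l_0+j:35J<j<36J\}.$$
Call $j$ *usable* if $l_0+j$ is $H$-rich. Choose integers $35J=j_0<\dots<j_{40}=36J$ so that each window $(j_{i-1},j_i)$ contains at least $J/100$ usable scales. We have $|\mathbb L_r|\le CL^{108J}$. So by Lemma 4.1, with probability $1-o(1)$, every $z\in\mathbb L_r$ has nice data at some usable scale in every window.

Generate the holes in two stages. Each site becomes a *candidate* with probability $r^{1/6}$, and each candidate then produces a hole with probability $r^{1/6}$. A ball of radius $\rho_{35J}$ contains $O(r^{-1/12})$ sites. So the probability that some site has $40$ candidates within that distance is $O(r^{-3+40/12})=o(1)$.

Off this event, each candidate $z$ has an index $i(z)$ such that no candidate is at a distance from $z$ in $(\rho_{j_{i(z)}},\rho_{j_{i(z)-1}}]$. Process the candidates in increasing order of $i(z)$. Keep $z$ as a *centre* unless it lies within $\rho_{j_{i(z')}}$ of an earlier centre $z'$, in which case assign it to $z'$.

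Because of the empty annuli, the balls $B(z,\rho_{j_{i(z)-1}}/8)$ about the centres are disjoint. For every $j$ in the window $(j_{i(z)-1},j_{i(z)})$, this ball contains $B(z,16\rho_j)$. In turn, $B(z,\rho_j)$ contains the possible holes of $z$ and of all candidates assigned to it.

At each centre, select the smallest usable $j$ in its window with nice data. Define the dives at all selected balls, and let the outer paths be what remains. The event that a given set of scales is selected is determined by the candidates and these outer paths. Indeed, shells at rejected scales are disjoint from all selected dives, and niceness at a selected scale depends only on the local data.

Condition on the candidates, the selected scales and the outer paths. The collections $\omega_z$ of dives at the centres are then independent. Each has a law $P_z$ giving probability at least $c_0$ to the switch event $\mathcal S_z$. Independently, each centre is *holed*, meaning that its ball contains a hole, with probability $q_z\le40r^{1/6}\le c_0$.

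**Step 3: resampling.** Independently at each centre, we construct $\omega'_z$ of law $P_z$ so that:

- if $z$ is holed, then $\omega'_z$ is a switch;
- if $z$ is not holed, then $\omega'_z=\omega_z$ or $\omega_z$ is a switch.

When $z$ is holed, sample $\omega'_z$ from $P_z(\cdot\mid\mathcal S_z)$. When $z$ is not holed and $\omega_z\notin\mathcal S_z$, keep $\omega_z$. In the remaining case, sample from the normalization of
$$P_z-q_zP_z(\cdot\mid\mathcal S_z)-(1-q_z)P_z(\cdot\cap\mathcal S_z^c).$$
This measure is nonnegative because $q_z\le P_z(\mathcal S_z)$, and its mass is the probability of that case. If the selection in Step 2 fails, change nothing. The new list $\omega'$ has the same law as the original list $\omega$.

In $\omega'$, delete the links of the switches at the holed centres. There are at most $m:=\ell_0|\mathbb L_r|$ of them. Suppose a connection between the spheres of $\partial A$ survives. It gives a chain of outer paths in which consecutive members intersect or are joined through the dives at a single centre.

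By (S2), a holed centre joins no two distinct outer paths. At any other centre, either the dives are unchanged, or (S1) joins the same outer paths in $\omega$. Outer paths, and dives at centres that are not holed, avoid all holes and have diameter at least $r$. So $\omega$ has an open crossing.

By Proposition 5.1, this has probability $o(1)$ as $J\to\infty$. All the errors are uniform in the decoration and in $H$, so a large fixed $J$ completes the proof. ∎

## 7. Good balls and finite ramification

Fix two realized limits for the same $p$, possibly along different sequences, and mark the second with tildes. We allow the second to be composed with an orthogonal map of $\mathbb R^3$, which preserves all the properties above. Couple them so that they have the same $W$ and are conditionally independent given $W$. We write $n$ for the index of both sequences.

Then $(W,(Z,\tilde Z))$ is a decorated Brownian motion. Indeed, given $W$, the past and future of each decoration at a fixed time are independent, with laws depending only on the corresponding increments of $W$. This property passes to the conditionally independent pair. Stopping times are treated as in Section 3.

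Fix an integer $u\ge1$; we take $u=1$ until Section 9. Define
$$\mathcal W_J=\{uJ+1,\dots,(u+1)J\},\qquad\mathbb G_J=\rho_{(u+1)J+1}\mathbb Z^3\cap B(0,J).$$
Apply Lemmas 4.1 and 4.2 to one path, with $\delta=1/100$ and $M=3u+4$. Take $\Lambda,m$ from Proposition 6.1 for the resulting $k_0,\varepsilon_0$. By (4), we can choose $c_1>0$ with $c_1\alpha_j\le\beta\alpha_{j+l}$ for all $j$ and all $l\in\Lambda$. Put
$$H_j=\{(z,\tilde z):z\ge c_1\alpha_j\}.$$

Call $B=B(x,\rho_j)$ *good* if its pieces are $(H_j,m)$-blocked and (6) holds for both limits. By Lemma 3.3, all scales in $j+\Lambda$ are $H_j$-rich. Proposition 6.1, Section 4 and the Borel–Cantelli lemma give:

$$\text{a.s., for large }J,\text{ each }x\in\mathbb G_J\text{ has at most }3J/100\text{ scales in }\mathcal W_J\text{ that are not good.}\tag{10}$$

Fix blocking links for each good ball. They are links of $W$, since the pieces include every visit to the shell. Deleting their interiors leaves at most $m+1$ closed time intervals. The *cell* $V_B$ is the union of those whose images lie in a component of the remaining trace that meets $\bar B$. Writing $aB$ for the concentric dilate of $B$, we have
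$$W^{-1}(B)\subset V_B,\qquad W(V_B)\subset8B.$$

**Proof of Theorem 3.** By (10), every point of $\mathcal K_\infty$ lies in arbitrarily small good balls $B$. The set $W(V_B)$ is then a neighbourhood of that point in $\mathcal K_\infty$. Its boundary lies in the image of the at most $2m$ link endpoints. ∎

**Proposition 7.1.** For $T\in\{1,\infty\}$, $d_T$ descends to a metric on $\mathcal K_T$ that induces the Euclidean topology.

*Proof.* If $W_s=W_t$, stability of intersections and continuity give $d_T(s,t)=0$. For $T=1$, we use here that the times $0$ and $1$ are simple.

Suppose instead that $W_s\in B$ and $W_t\notin16B$ for a good ball $B$ of scale $j$. If $s,t$ are simple, contract as in Lemma 3.1. A unit flow from $\hat s$ to $\hat t$ has flux at least $1/m$ through some link of $B$. Hence $d_T(s,t)\ge c_1\alpha_jm^{-p}$. By continuity, this bound holds for all such $s,t$.

So $d_T$ is a metric on the trace, and $d_T$-convergence implies Euclidean convergence. The converse follows from continuity of $d_T$, because bounded sets have bounded time preimages. ∎

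**Lemma 7.2.** Suppose each $x\in\mathbb G_J$ has at least $J/3$ *allowed* balls $B(x,\rho_j)$ with $j\in\mathcal W_J$. Let $\pi$ be a probability measure on $B(0,R)$, with $J$ large in terms of $R$. There are two families of allowed balls such that:

(i) in the first, the balls $\frac12B$ cover $B(0,R)$, the balls $\frac1{10}B$ are disjoint, and $\sum\pi(16B)\le C$;

(ii) in the second, the balls $16B$ are disjoint and $\sum\pi(\frac12B)\ge c$.

The constants depend only on $u$.

*Proof.* Let $\pi'=\pi+\rho_J\mathrm{Leb}|_{B(0,R+2)}$. For $x\in\mathbb G_J\cap B(0,R+1)$, telescoping gives
$$\prod_{j\in\mathcal W_J}\frac{\pi'(B(x,\rho_{j-1}))}{\pi'(B(x,\rho_{j+1}))}\le C^J.$$
Every factor is at least one. So some allowed ball $B_x$ satisfies $\pi'(LB_x)\le C^3\pi'(L^{-1}B_x)$.

Apply the finite Vitali covering lemma, with dilation factor $3$, to the balls $\frac1{10}B_x$. This gives (i). Applying it to the balls $16B_x$ gives $1\le\sum\pi'(48B)\le C^3\sum\pi'(\frac12B)$. This yields (ii), since the mass of $\pi'-\pi$ tends to zero. ∎

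## 8. Uniqueness

Fix a realization. A *datum* $(U,\mu)$ is a bounded $\mathcal T$-set together with a balanced measure, for some finite set $\mathcal T$ of simple times. Write $\tilde E\preceq\kappa E$ if
$$\limsup_n\big(\tilde E^n_U(\mu)-\kappa E^n_U(\mu)\big)\le0\quad\text{for every datum.}$$
For fixed $U$ and $\mathcal T$, this is automatically uniform over bounded sets of $\mu$. The reason is that the $p$-th roots of the energies are uniformly bounded seminorms on a finite-dimensional space.

**Proposition 8.1.** A.s., $\tilde E^n_U(\mu)-E^n_U(\mu)\to0$ for every datum.

*Proof.* Fix a datum with $\mu\ne0$, and a large $J$. Below, $o(1)$ refers to $n\to\infty$. The symbol $\varepsilon_J$ denotes a quantity independent of $n$ that tends to zero as $J\to\infty$ for the fixed datum. Constants $c,C$ depend on neither the datum nor $J$.

**Step 0: local energy estimates.** Add to $\mathcal T$ the link endpoints of all good balls indexed by $\mathbb G_J\times\mathcal W_J$. Contract both walks as in Lemma 3.1. This changes the energies by $o(1)$, and we omit the hats.

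Let $\vartheta$ be an optimal flow for $(U,\mu)$ in the first graph. Let $\Gamma$ put mass $a_n^{-1}|\vartheta(e)|^p$ at the rescaled midpoint of each edge $e$. An optimal flow has no directed cycle. So $\vartheta$ is a superposition of simple directed paths between points of $\operatorname{supp}\mu$, of total weight at most $|\mu|$.

Call a good ball $B$, of scale $j$, *ordinary* if $16B$ avoids $W(\partial U\cup\operatorname{supp}\mu)$. Each link $I$ of an ordinary ball is contained in $U$ or disjoint from it. For $I\subset U$, let $\phi_I$ be the absolute flux through $I$, and put $\Phi_B=\sum_I\phi_I$.

By Lemma 3.1, such a link is attached to the rest of the graph only at its ends, and it carries energy $\phi_I^pZ(I)+o(1)$. Hence
$$\Gamma(16B)+o(1)\ \ge\ \sum_I\phi_I^pZ(I)\ \ge\ c\,\alpha_j\Phi_B^p.\tag{11}$$

Every path of the superposition that meets the cell must traverse a link. By acyclicity, all traversals of a given link have the same direction. So the paths meeting the cell have total weight at most $\Phi_B$.

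The restriction of $\vartheta$ to $V_B\cap U$ is optimal for its own divergence, which has total variation at most $2\Phi_B$. By (6), each component of this subgraph has normalized diameter at most $C\alpha_j$. Therefore
$$\Gamma(\tfrac12B)\le C\alpha_j\Phi_B^p.\tag{12}$$

For a good ball that is not ordinary, the same argument gives $\Gamma(\frac12B)\le C_{U,\mu}\alpha_j$. Here we use that the flux at each link endpoint is at most $|\mu|$, and that $V_B\cap U$ has a bounded number of intervals.

**Step 1: a bi-Lipschitz bound.** Let $\lambda_J$ be a median of the ratios $\tilde\alpha_j/\alpha_j$ over $j\in\mathcal W_J$. Allow the good balls with $\tilde\alpha_j\le\lambda_J\alpha_j$. By (10), Lemma 7.2 applies.

Let $f$ attain (2) in the second graph. If $p=2$, let $\tilde\Gamma$ be the measure with edge masses $\tilde a_n|df(e)|^2$, whose total mass is at most one. If $p=1$, set $\tilde\Gamma=0$ and read the factors $\tilde\Gamma(\cdot)^{1/q}$ below as $1$. Take the family in Lemma 7.2(i), with $\pi$ proportional to $\Gamma/|\Gamma|+\tilde\Gamma$.

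As $B$ ranges over this family, the intervals of the sets $V_B\cap U$ cover $U$. Consider a path of the superposition, from $s$ to $t$. The intervals whose graphs meet this path form a connected family containing $s$ and $t$. By Lemma 3.1(a), their graphs in the second walk also form a connected family. So $|f(s)-f(t)|$ is at most the sum of the oscillations of $f$ on them.

By (6), the intervals of an ordinary ball contribute at most $C\tilde\alpha_j^{1/p}\tilde\Gamma(16B)^{1/q}$ to this sum. At each scale, at most $C_{U,\mu}$ balls of the family are not ordinary. By (4), their total contribution is at most $C_{U,\mu}\sum_{j>J}\tilde\alpha_j^{1/p}=\varepsilon_J$.

Integrate over the paths, then apply (11), Hölder's inequality and Lemma 7.2(i):
$$\begin{aligned}\tilde E^n_U(\mu)^{1/p}&\le C\sum_{B\text{ ordinary}}\Phi_B\,\tilde\alpha_j^{1/p}\,\tilde\Gamma(16B)^{1/q}+\varepsilon_J+o(1)\\&\le C\lambda_J^{1/p}E^n_U(\mu)^{1/p}+\varepsilon_J+o(1).\end{aligned}\tag{13}$$

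Since $\tilde Z\not\equiv0$, this forces $\liminf\lambda_J>0$. Exchanging the two limits gives $\limsup\lambda_J<\infty$. Hence a.s. $\tilde E\preceq CE$ and $E\preceq C\tilde E$. In particular, $\tilde\alpha_j\asymp\alpha_j$.

**Step 2: a dichotomy.** We show that for each $\kappa>0$,
$$\text{either }\ \tilde E\preceq\kappa E\ \text{ a.s., or }\ E\preceq\kappa^{-1}\tilde E\ \text{ a.s.}\tag{14}$$
Set
$$H_j^-=H_j\cap\{\tilde z\le\kappa z\},\qquad H_j^+=H_j\cap\{\tilde z\ge\kappa z\}.$$
By Lemma 3.3, each scale in $j+\Lambda$ is rich for at least one of these two sets. Give $j$ a sign for which at least half of $j+\Lambda$ is rich. These signs are deterministic, and one of them occupies at least half of $\mathcal W_J$ for infinitely many $J$.

Suppose it is the minus sign. Allow the balls at minus scales that are good with $H_j^-$ in place of $H_j$, and use their $H_j^-$-links in Step 0. The proof of (10) shows that a.s. Lemma 7.2 applies for infinitely many $J$.

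For the fixed realization, let $\kappa_*$ be the least constant with $\tilde E\preceq\kappa_*E$. It is finite by Step 1. Suppose that $\kappa_*>\kappa$.

Take the family in Lemma 7.2(ii), with $\pi=\Gamma/|\Gamma|$. At most $C_{U,\mu}$ of its balls are not ordinary. The links $I\subset U$ of its ordinary balls are disjoint, and (11) and (12) give
$$\Sigma:=\sum_I\phi_I^pZ(I)\ \ge\ cE^n_U(\mu)-\varepsilon_J-o(1).\tag{15}$$

Delete the interiors of these links from $U$ to obtain $U'$. Let $\mu'$ be the divergence of $\vartheta$ restricted to $U'$. Then $\mu'$ is balanced and
$$E^n_{U'}(\mu')=E^n_U(\mu)-\Sigma+o(1).$$
As $n$ varies, $U'$ takes finitely many values and $\mu'$ stays bounded. So we may apply $\tilde E\preceq\kappa_*E$ to $(U',\mu')$.

In the second graph, take an optimal flow for $(U',\mu')$ and send the original signed fluxes optimally through the links. Since $\tilde Z(I)\le\kappa Z(I)$, we obtain
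$$\tilde E^n_U(\mu)\le\kappa_*\big(E^n_U(\mu)-\Sigma\big)+\kappa\Sigma+o(1).$$
Insert (15), let $n\to\infty$, and then let $J\to\infty$. Because $c$ does not depend on the datum,
$$\tilde E\preceq\big(\kappa_*-c(\kappa_*-\kappa)\big)E.$$
This contradicts the definition of $\kappa_*$, so $\kappa_*\le\kappa$.

If the sign is plus, the links satisfy $\tilde Z(I)\ge\kappa c_1\alpha_j\ge c\tilde\alpha_j$ by Step 1. The same argument with the two limits exchanged gives the second alternative in (14).

**Step 3: conclusion.** The second alternative implies $\Delta\le\kappa^{-1}\tilde\Delta$. This is impossible for $\kappa>1$, since $\mathbb E\Delta(0,1)=\mathbb E\tilde\Delta(0,1)=1$. Letting $\kappa\downarrow1$ gives $\tilde E\preceq E$ a.s. The reverse relation follows by symmetry. ∎

**Proof of Theorem 1.** Proposition 8.1 gives $\tilde Z=Z$, $\tilde\Delta=\Delta$ and $\tilde d_1=d_1$. It also gives $\tilde d_\infty=d_\infty$. To see this, take $U=[0,T]$ for a large cut time $T$. By Lemma 3.1, the path after $T$ does not affect limiting distances before $T$.

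Conditionally independent random variables that are a.s. equal are functions of the conditioning variable. Thus all realized limits are the same measurable function of $W$. By Proposition 3.2, every subsequence has a realized limit, so the full sequence converges. The convergence is joint in $p$ because both limits are functions of $W$. Proposition 7.1 identifies the topology. Invariance under orthogonal maps holds because we allowed one in the second limit.

We now know that $a_{\lfloor nt\rfloor}/a_n\to\alpha(t)$ along all integers. So $\alpha$ is monotone and multiplicative, which means $\alpha(t)=t^{\theta_p}$. By (1) and Lemma 3.1(c), $b_p(n)/a_n\to\mathbb EZ(0,1)>0$. Dividing $d_T$ by this constant defines $\mathsf D_{p,T}$. Comparing the limits along $n$ and $\lfloor\lambda n\rfloor$ gives the scaling rule.

Finally, $\theta_2\ge1-\zeta$ by (5), and $\theta_2\le\theta_1$ because $D_2\le D_1$. The bound $\theta_1\le5/6$ follows from Corollary 4, proved below without using it, and [Sh, Theorem 1.1]. ∎

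## 9. The diffusion and the block graph

We use Croydon's theorem [C2, Section 7]. It concerns rooted resistance metric spaces with compact closed balls, regular recurrent forms, locally finite measures of full support, and continuous maps to a fixed Polish space. Suppose such spaces converge in the spatial Gromov–Hausdorff-vague topology and
$$\lim_{R\to\infty}\liminf_n R_n\big(\text{root},B_n(\text{root},R)^c\big)=\infty.\tag{16}$$
Then the images of the associated Markov processes converge in law.

**Proof of Theorem 2.** Work in a realized limit with $p=2$, and write $\mathsf R=\mathsf D_{2,\infty}$.

On a finite set of distinct points, $\mathsf R$ is a nondegenerate limit of effective resistance metrics. The conductances of the corresponding reduced networks are bounded by the reciprocal resistances, so they converge along a subsequence. Hence $\mathsf R$ is a resistance metric and determines a resistance form [K].

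Let $T$ be a cut time of $W$. By Lemma 3.1, $\mathsf R$ adds in series at $W_T$. Moreover, the normalized discrete resistance from $0$ to the whole trace after time $nT$ is at least $\mathsf R(0,W_T)-o(1)$.

The supremum of $\mathsf R(0,W_T)$ over cut times is positive. Its law is invariant under multiplication by $\lambda^{\theta_2}$, so it is infinite. This proves compactness of closed balls, recurrence and (16).

For $x$ visited before a cut time $T$, the potential
$$\mathsf R(x,W_T)+\mathsf R(\cdot,W_T)-\mathsf R(x,\cdot)$$
has finite energy, is positive at $x$, and vanishes on the trace after $T$. Multiplying such potentials by bounded functions of finite energy shows that the compactly supported functions of finite energy separate points. They form an algebra, so the form is regular by the Stone–Weierstrass theorem. The graph $G$ satisfies the same hypotheses because it has infinitely many separating edges.

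By the subadditive ergodic theorem, $G_{0,n}$ has $(v/2+o(1))n$ edges, and $v>0$ by transience. Put mass $2/(vn)$ at the rescaled time at which each edge is first traversed. These measures converge vaguely to Lebesgue measure in probability, and hence a.s. along a further subsequence. Their images agree with the degree measure divided by $vn$, up to moving mass along single edges.

Matching points with equal time parameters now gives spatial Gromov–Hausdorff-vague convergence to $\mathcal K_\infty$, equipped with $\mathsf R$ and the occupation measure. Croydon's theorem gives convergence of the quenched laws of the rate-one walks in this coupling. Averaging gives annealed convergence, and the limit does not depend on the subsequence.

The rescaled jumps have size $\sqrt{3/n}$, so the limit is continuous. The law of large numbers for the holding times transfers the result to discrete time. Self-similarity follows from the regular variation of $b_2$. ∎

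**Proof of Corollary 4.** Let $\ell_N$ be the end-to-end $D_p$-distance in $\mathcal B_N$, and work in a realized limit.

*Lower bound.* For large $n$, two time blocks of the walk meet exactly when the Brownian blocks do. Lift an optimal unit flow from $\mathcal B_N$ to $G_{0,n}$ by routing it inside each block between chosen intersection vertices. Let $Q_N$ be one plus the maximal degree of $\mathcal B_N$. Each lattice edge lies in at most $Q_N$ blocks, so convexity gives
$$Z(0,1)\le CQ_N^2\,\ell_N\max_{i<N}\Delta\big(i/N,(i+1)/N\big).$$
In probability, $Q_N=N^{o(1)}$ by [BH, Section 3.4], and the maximum is at most $N^{-\theta_p+o(1)}$ by (1). By Proposition 7.1, $Z(0,1)>0$ a.s. Hence $\ell_N\ge N^{\theta_p-o(1)}$.

*Upper bound.* Take $u$ large in Section 7, and choose $J$ so that $\rho_{(u+1)J}\asymp N^{-1/2+1/u}$. All radii in the window are then at most $N^{-1/2+2/u}$. Standard Brownian estimates show that, with probability $1-o(1)$:

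- every block has diameter less than the smallest of these radii;
- every time interval in $[0,1]$ whose image has diameter at most $16N^{-1/2+2/u}$ meets at most $N^{5/u}$ blocks.

Represent each interval of $V_B\cap[0,1]$ by the blocks it meets, together with their neighbours. This subgraph of $\mathcal B_N$ has diameter $O(N^{5/u})$ and lies spatially in $16B$. Intervals with intersecting images give intersecting subgraphs.

These are the only properties of the second graph used in deriving (13). That argument, with $U=[0,1]$, $\mu=\delta_0-\delta_1$, and $N^{5/u}$ in place of $\tilde\alpha_j$, gives
$$\ell_N^{1/p}\le C_uN^{5/(pu)}\Big[\big(Z(0,1)/\alpha_{(u+1)J}\big)^{1/p}+J\Big].$$
So $\ell_N\le N^{\theta_p+6/u}$ with probability $1-o(1)$. Since $u$ is arbitrary, the first assertion follows.

*Dimension.* We apply the Hölder argument of [Sh], which Proposition 7.1 now makes available at every point. Let $F\subset\mathcal K_\infty$ be connected, and suppose it contains $x$ and another point. The function $t\mapsto\mathsf D_{1,\infty}(x,W_t)$ maps $W^{-1}(F)$ onto a nondegenerate interval. By (1) and the Borel–Cantelli lemma, a.s. these functions are locally Hölder of every order below $\theta_1$, simultaneously for all $x$. Hence $\dim W^{-1}(F)\ge\theta_1$, and Kaufman's theorem gives $\dim F\ge2\theta_1$. ∎

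## References

[AG] M. Aizenman, G. Grimmett, Strict monotonicity for critical points in percolation and ferromagnetic models, *J. Stat. Phys.* 63 (1991).

[ALS] J. Aru, T. Lupu, A. Sepúlveda, The first passage sets of the 2D Gaussian free field: convergence and isomorphisms, *Comm. Math. Phys.* 375 (2020). Section 2 treats arbitrary finite networks.

[BH] J. Bäumler, T. Hutchcroft, On self-similar random quotients of the line, arXiv:2610.39953.

[BL] K. Burdzy, G. Lawler, Rigorous exponent inequalities for random walks, *J. Phys. A* 23 (1990).

[C1] D. Croydon, Random walk on the range of random walk, *J. Stat. Phys.* 136 (2009).

[C2] D. Croydon, Scaling limits of stochastic processes associated with resistance forms, *Ann. Inst. H. Poincaré Probab. Statist.* 54 (2018).

[CLSX] G. Cai, X. Li, D. Shiraishi, A. Xia, The boosted loop-erased random walk, arXiv:2610.32821.

[CS] D. Croydon, D. Shiraishi, Scaling limit for random walk on the range of random walk in four dimensions, *Ann. Inst. H. Poincaré Probab. Statist.* 59 (2023).

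[DG] J. Ding, E. Gwynne, Up-to-constants comparison of Liouville first passage percolation and Liouville quantum gravity, *Sci. China Math.* 66 (2023).

[DGRSY] H. Duminil-Copin, S. Goswami, A. Raoufi, F. Severo, A. Yadin, Existence of phase transition for percolation using the Gaussian free field, *Duke Math. J.* 169 (2020).

[DW] J. Ding, M. Wirth, Percolation for level-sets of Gaussian free fields on metric graphs, *Ann. Probab.* 48 (2020).

[GM] E. Gwynne, J. Miller, Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$, *Invent. Math.* 223 (2021).

[HLPS] S. Hernández-Torres, X. Li, E. Procaccia, D. Shiraishi, Rotational invariance of chemical distance in low-intensity random interlacements, arXiv:2612.01051.

[K] J. Kigami, Resistance forms, quasisymmetric maps and heat kernel estimates, *Mem. Amer. Math. Soc.* 216 (2012).

[L1] G. Lawler, Hausdorff dimension of cut points for Brownian motion, *Electron. J. Probab.* 1 (1996), no. 2.

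[L2] G. Lawler, Cut times for simple random walk, *Electron. J. Probab.* 1 (1996), no. 13.

[L3] G. Lawler, Strict concavity of the intersection exponent for Brownian motion in two and three dimensions, *Math. Phys. Electron. J.* 4 (1998).

[Lu] T. Lupu, From loop clusters and random interlacements to the free field, *Ann. Probab.* 44 (2016).

[MP] P. Mörters, Y. Peres, *Brownian Motion*, Cambridge University Press, 2010.

[MY] J. Miller, Y. Yuan, Existence and uniqueness of the canonical Brownian motion in non-simple conformal loop ensemble gaskets, arXiv:2512.04807.

[Sh] D. Shiraishi, Graph distance and percolation dimension of three-dimensional Brownian motion, arXiv:2610.32137.

[SW] D. Shiraishi, S. Watanabe, Graph distance and effective resistance of the four-dimensional random walk trace, arXiv:2602.17076.
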